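\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\overline{\mathcal H}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bR}{\mathbf R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title[Parabolic operators in time-dependent graph domains]{The Dirichlet problem for parabolic operators with rough coefficients in time-dependent graph domains}
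\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cH=\partial_t-\div_{\lambda,x}A(x,t)\nabla_{\lambda,x}$, where $A$ is a real, measurable, possibly non-symmetric elliptic matrix, and let $\psi$ be a Lip$(1,1/2)$ function. We show that parabolic measure for $\cH$ in $\{\lambda>\psi(x,t)\}$ is an $A_\infty$ weight if and only if the half-order time derivative of $\psi$ is in parabolic BMO. The case $\psi=0$ is a theorem of Auscher, Egert and Nystr\"om. The same equivalence holds for coefficients satisfying an $L^2$ Carleson condition, which answers a question of Bortz, Ferris, Hidalgo-Palencia and Hofmann. The proof does not use the solution of the Kato problem.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Dahlberg \cite{Da} proved that harmonic measure on a Lipschitz graph is an $A_\infty$ weight. The obvious analogue for the heat equation is false: Kaufman and Wu \cite{KW} found Lip$(1,1/2)$ graphs on which caloric measure and surface measure are not mutually absolutely continuous. Lewis and Murray \cite{LM} recovered the $A_\infty$ property for \emph{regular} graphs, those with half a time derivative in parabolic BMO. Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN} proved that regularity is also necessary. See \cite{BHHW} for recent work on the heat equation beyond graphs.

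Two classes of variable coefficients have been studied. In the first, the oscillation of the coefficients satisfies a Carleson condition of Dahlberg--Kenig--Pipher type. Here regularity of the graph is known to be sufficient \cite{HL01,RN,DPP}. Bortz, Ferris, Hidalgo-Palencia and Hofmann \cite{BFHH} proved necessity under a stronger $L^1$ Carleson condition, provided that the matrix is symmetric or that the adjoint measure is also in $A_\infty$. They asked whether the natural $L^2$ condition is enough. The corresponding elliptic problem was solved in \cite{HMMTZ}.

In the second class the coefficients are merely measurable, but independent of the transversal variable. Auscher, Egert and Nystr\"om \cite{AEN} proved the $A_\infty$ property in the half-space, extending the elliptic theorem of \cite{HKMP} by means of their solution of the parabolic Kato problem \cite{AEN2}. Dindo\v s, Pipher and Ulmer \cite{DPU} later solved the regularity problem there. The theorem of \cite{AEN} transfers to time-independent Lipschitz graphs. As is pointed out in that paper, the transfer breaks down when the graph moves, since flattening the boundary then changes the form of the equation.

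We prove that in both classes the $A_\infty$ property holds exactly when the graph is regular. We need no symmetry, no smallness, and no assumption on the adjoint measure.

\subsection{The domain and the coefficients}
Let $n\ge1$. Points of $\R^{n+2}$ are written $Y=(X,t)=(\lambda,z)$, with $X=(\lambda,x)\in\R\times\R^n$ and $z=(x,t)$. The operators $\nabla$ and $\div$ act in $X$, and \emph{affine} always means affine and independent of $t$. Put
\[
\|z\|=\max\{|x_1|,\dots,|x_n|,|t|^{1/2}\},\qquad \|Y\|=\max\{|\lambda|,\|z\|\}.
\]
The corresponding open balls $\Delta_r(z)\subset\R^{n+1}$ and $V_r(Y)\subset\R^{n+2}$ are called cubes. We omit the centre when it is the origin, and we write $c\Delta_r(z)=\Delta_{cr}(z)$.

Suppose that $|\psi(z)-\psi(z')|\le L\|z-z'\|$, and set
\[
\delta(Y)=\lambda-\psi(z),\qquad \Omega=\{\delta>0\}.
\]
We consider $\cH=\partial_t-\div A\nabla$ and $\cH^*=-\partial_t-\div A^*\nabla$ in $\Omega$, where $A$ is a real measurable matrix with
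\begin{equation}\label{ell}
A\xi\cdot\xi\ge\kappa|\xi|^2,\qquad |A\xi|\le\kappa^{-1}|\xi|\qquad(\xi\in\R^{n+1}).
\end{equation}
For a function $f(z,r)\ge0$ and a cube $\Delta$ of radius $\rho$, let
\[
\|f\|_{\Delta,\eps}^2=\int_\eps^\rho\fint_\Delta f(z,r)^2\,\frac{\d z\d r}{r},\qquad \|f\|_\Delta=\|f\|_{\Delta,0}.
\]
A bounded $f$ with $\sup_\Delta\|f\|_\Delta<\infty$ is a \emph{Carleson function}. We call $\psi$ \emph{regular} if
\[
\beta(z,r)=\frac1r\min_{\ell\text{ affine}}\Big(\fint_{\Delta_r(z)}|\psi-\ell|^2\Big)^{1/2}
\]
is a Carleson function. This says that the graph is parabolic uniformly rectifiable. It is quantitatively equivalent to $D_t^{1/2}\psi$ belonging to parabolic BMO; see \cite{HL96,HLN} and \cite[Section 2]{BHMN}.

We say that $A$ satisfies the \emph{weak DKP condition} if
\[
\osc(z,r)=\Big(\fint_{\cW(z,r)}|A-\la A\ra_{\cW(z,r)}|^2\Big)^{1/2},\qquad \cW(z,r)=(\R\times\Delta_r(z))\cap\{r/4<\delta<r\},
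\]
is a Carleson function. Here and below $\la\cdot\ra$ denotes an average. The usual $L^2$ Carleson condition on $\delta|\nabla A|+\delta^2|\partial_tA|$ implies this one, by Poincar\'e's inequality.

\subsection{Parabolic measure}
A weak solution is a function $u$ with $u,\nabla u\in L^2_{\rm loc}$ that solves the equation in the sense of distributions. Parabolic measure $\omega^Y$ represents the value at $Y$ of the solution of the Dirichlet problem with continuous, compactly supported data; see \cite{N} and \cite[Section 1.3]{AEN}. We regard it as a measure on $\R^{n+1}$ through the parametrization $z\mapsto(\psi(z),z)$, under which surface measure is comparable to $\mathrm dz$. To a cube $\Delta_0$ of radius $\rho_0$ and centre $(x_0,t_0)$ we associate the pole
\[
Y(\Delta_0)=\big(\psi(x_0,t_0)+2(1+L)M\rho_0,\ x_0,\ t_0+M^2\rho_0^2\big),
\]
where $M=M(n,L)$ is a fixed large constant.

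\begin{defn}\label{Ainf}
Parabolic measure belongs to $A_\infty$ if for every $\eps>0$ there is $\eps'>0$ with the following property. For all cubes $\Delta\subset\Delta_0$ and all Borel sets $F\subset\Delta$, the measure $\omega=\omega^{Y(\Delta_0)}$ satisfies
\[
\omega(F)<\eps'\omega(\Delta)\quad\Longrightarrow\quad|F|<\eps|\Delta|.
\]
The definition for $\cH^*$ is obtained by reversing time.
\end{defn}

This property is equivalent to solvability of the Dirichlet problem in $L^q$, with control of the non-tangential maximal function, for some $q<\infty$; see \cite[Theorem 6.2]{N} and the discussions in \cite{AEN,BFHH}.

\subsection{Statement of the main results}

\begin{thm}\label{main}
Let $A=A(x,t)$ satisfy \eqref{ell} and be independent of $\lambda$. The following are equivalent.
\begin{enumerate}
\item[(i)] The function $\psi$ is regular.
\item[(ii)] Parabolic measure for $\cH$ in $\Omega$ belongs to $A_\infty$.
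\item[(iii)] Parabolic measure for $\cH^*$ in $\Omega$ belongs to $A_\infty$.
\end{enumerate}
The constants in each statement depend only on $n$, $\kappa$, $L$ and the constants in either of the other two.
\end{thm}

\begin{thm}\label{main2}
The same equivalence holds if $A=A(\lambda,x,t)$ satisfies \eqref{ell} and the weak DKP condition. The constants then also depend on $\sup_\Delta\|\osc\|_\Delta$.
\end{thm}

For $\psi=0$, Theorem \ref{main} is the main theorem of \cite{AEN}. For $A=I$ it combines \cite{LM} and \cite{BHMN}. To our knowledge, neither implication between (i) and (ii) was known for general $A(x,t)$ and time-dependent $\psi$. In Theorem \ref{main2} the main point is that (ii) implies (i). This answers the question in \cite{BFHH} and also removes the hypothesis on symmetry or on the adjoint.

The exponent $q$ of solvability cannot be chosen independently of $A$, even for symmetric matrices in the half-space; this was recently shown by Nystr\"om \cite{N26}. One step of our proof uses compactness, so our constants are not explicit.

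\subsection{Outline of the proof}\label{outline}
We show that on most cubes the Green function nearly solves an equation with constant coefficients. We then show that its distance to affine functions is a Carleson function as soon as \emph{either} the graph \emph{or} parabolic measure is well behaved.

Several ingredients come from earlier work. Approximating the Green function by affine functions in a Carleson sense, and deducing $A_\infty$ through the criterion of \cite{FKP}, is the strategy of \cite{DLM,BTZ} and, in the parabolic half-space, of \cite{BES}. The variational quantities and the multiscale Poincar\'e inequality in Section \ref{sec3} come from quantitative homogenization \cite{ABM,AKM,AK}. The observation made here is that these quantities obey a Carleson estimate for every measurable matrix, with no periodicity or randomness. This replaces the Kato estimate. Section \ref{sec5} uses the transform of Baiocchi \cite{Ba}.

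From now on $A$ satisfies the hypotheses of one of the two theorems. Unless stated otherwise, constants depend only on $n,\kappa,L$ and, in Theorem \ref{main2}, on the weak DKP constant.

\subsubsection*{Measures of flatness}
Fix $\Delta_0$, of radius $\rho_0$. Let $\omega$ and $G$ be parabolic measure and the Green function with pole $Y(\Delta_0)$. Thus $\cH^*G=0$ in $\Omega$ away from the pole, and we extend $G$ by zero. Put
\[
m(z,r)=\omega(\Delta_r(z))/|\Delta_r|.
\]
A pair $(z,r)$ is \emph{admissible} if $z\in4\Delta_0$ and $0<r\le4\rho_0$.

To \emph{normalize at} $(z,r)$ means to translate $(\psi(z),z)$ to the origin, dilate parabolically by $1/r$, and divide $G$ by $r\,m(z,r)$ and $\omega$ by $r^{n+2}m(z,r)$. We keep the same symbols, so that afterwards $\psi(0)=0$ and $m(0,1)=1$. In these coordinates $\ell$ denotes the affine function attaining $\beta(0,2)$, and
\[
y=\lambda-\ell(x).
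\]
The coefficients of $\ell$ are bounded in terms of $n$ and $L$. Fix a power of two $H=H(n,L)\ge4(1+L)$ such that $|\ell|\le H/2$ on $\Delta_1$, and let
\[
B_r(z)=(\psi(z)-Hr,\psi(z)+Hr)\times\Delta_r(z).
\]
Define
\[
\gamma(z,r)=\frac1{r\,m(z,r)}\min_{p\text{ affine}}\fint_{B_r(z)\cap\Omega}|G-p|.
\]
Define also, with the right-hand sides normalized at $(z,r)$,
\[
b(z,r)=\beta(0,2)+\int_{\Delta_1}|\psi-\ell|\d\omega,\qquad
\Lambda(z,r)=b(0,1)+\min_{c\in\R}\int_{B_1}|G-cy_+|.
\]
These quantities are invariant under normalization. They are bounded, by Lemma \ref{green} below.

\subsubsection*{Two error terms}
Let $\mu$ be the exponent in Lemma \ref{green} and put $s=1-\mu/2$. Write $\|\cdot\|_s$ for the $C^s$ norm in the parabolic metric, and $\|\zeta\|_{1+s}=\|\zeta\|_s+\|\nabla\zeta\|_s$. Let $\zeta_\psi(z)=\zeta(\psi(z),z)$, and define $\zeta_\ell$ in the same way.

Proposition \ref{approx} provides a Carleson function $e$ with the following property. After normalizing at any admissible $(z,r)$, there is a constant matrix $\bar A$, with uniform ellipticity bounds, such that $\bH=\partial_t-\div\bar A\nabla$ satisfies
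\begin{equation}\label{e}
\Big|\int G\,\bH\zeta\d Y+\int\zeta_\psi\d\omega\Big|\le e(z,r)\|\zeta\|_{1+s}\qquad(\zeta\in C_0^\infty(B_1)).
\end{equation}
In Section \ref{sec2} we introduce a function $\alpha$ that measures the oscillation of $\omega$, and a related bounded function $a$. After normalizing at any admissible $(z,r)$, there are constants $\bar k\sim1$ and $\bar p\in\R^n$ such that
\begin{equation}\label{a}
\Big|\int\xi\,(\mathrm d\omega-\bar k\d z)\Big|+\Big|\int\xi\,(\nabla_x\psi-\bar p)\d z\Big|\le a(z,r)\|\xi\|_s
\end{equation}
for all $\xi$ supported in $\Delta_1$. Lemmas \ref{weak} and \ref{compare} give, for all cubes $\Delta\subset4\Delta_0$ and uniformly in $\eps$,
\begin{gather}
\|\beta\|_{\Delta,\eps}+\|\Lambda\|_{\Delta,\eps}\lesssim1+\|\gamma\|_{\Delta,\eps},\qquad \|\alpha\|_\Delta\lesssim1+\|\Lambda\|_\Delta,\label{out}\\
\|b\|_\Delta\lesssim1+\|\beta\|_\Delta,\qquad \|a\|_\Delta\lesssim1+\|\alpha\|_\Delta.\label{in}
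\end{gather}
It remains to bound $\gamma$ in terms of $b$, and separately in terms of $a$.

\begin{lem}[Key Lemma]\label{key}
Let $E$ be either $e+b$ or $e+a$. For every sufficiently small $\theta>0$ there are $N\ge1$ and $C_\theta$ such that
\[
\gamma(z,\theta r)\le C\theta\Lambda(z,r)+C_\theta\big(E(z,r)+E(z,Nr)\big)
\]
whenever $(z,Nr)$ is admissible. The constant $C$ does not depend on $\theta$.
\end{lem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Let $\Delta\subset4\Delta_0$. Since $\gamma$ is bounded, the Key Lemma and \eqref{out} give
\[
\|\gamma\|_{\Delta,\eps}\le C\theta\|\gamma\|_{\Delta,\eps}+C_\theta(1+\|E\|_\Delta).
\]
The left-hand side is finite for $\eps>0$. Fix $\theta$ with $C\theta\le1/2$, absorb, and let $\eps\to0$. With \eqref{out} and \eqref{in} we obtain
\begin{equation}\label{equiv}
1+\|\alpha\|_\Delta\sim1+\|\beta\|_\Delta\qquad(\Delta\subset4\Delta_0).
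\end{equation}
Let $k$ be the density of the absolutely continuous part of $\omega$, and put $m_\Delta=\omega(\Delta)/|\Delta|$.

Assume (i) and let $\Delta\subset\Delta_0$. By \eqref{equiv} and Lemma \ref{fkp}, $\fint_\Delta\log_+(m_\Delta/k)\le K$, where $K$ also depends on the constant in (i). Suppose $F\subset\Delta$ and $|F|\ge\eps|\Delta|$. By Chebyshev's inequality, $k\ge\exp(-2K/\eps)m_\Delta$ on a subset of $F$ of measure at least $\eps|\Delta|/2$. Hence $\omega(F)\ge\frac\eps2\exp(-2K/\eps)\,\omega(\Delta)$, which is (ii).

Assume (ii). Given $\Delta$, take $\Delta_0=4\Delta$. As $\omega$ is doubling, the standard properties of $A_\infty$ weights \cite{CF} bound $\fint_{4\Delta}\log_+(m_{4\Delta}/k)$. Lemma \ref{fkp} then bounds $\|\alpha\|_\Delta$, and \eqref{equiv} gives (i).

Regularity and the hypotheses on $A$ are preserved by reversing time and transposing $A$. So (i) is also equivalent to (iii).
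\end{proof}

\subsection{Organization of the paper}
Section \ref{sec2} collects facts about the Green function and about weights. Section \ref{sec3} proves \eqref{e}; it is the only place where the structure of $A$ is used. Section \ref{sec4} compares the measures of flatness. Section \ref{sec5} contains a rigidity argument, and Section \ref{sec6} proves the Key Lemma.

\section{Technical tools}\label{sec2}

We quote the classical boundary estimates: doubling, the comparison of Green function and parabolic measure, the Carleson, H\"older and Caccioppoli estimates, and the Riesz formula. See \cite{FS,FSY} and, for Lip$(1,1/2)$ domains, \cite{N}. They require only \eqref{ell}; symmetry plays no role, as noted in \cite[Section 1.3]{AEN}.

\begin{lem}\label{green}
There is $\mu\in(0,1/2]$ such that the following hold for $z\in100\Delta_0$ and $0<r\le100\rho_0$.
\begin{enumerate}
\item[(i)] $m(z,2r)\lesssim m(z,r)$ and $G(\psi(z)+r,z)\sim r\,m(z,r)$.
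\item[(ii)] $|G(Y)-G(Y')|\lesssim(\|Y-Y'\|/r)^\mu\,r\,m(z,r)$ for $Y,Y'\in B_r(z)$.
\item[(iii)] $\fint_{B_r(z)}|\nabla G|^2\lesssim m(z,r)^2$.
\item[(iv)] $\int\zeta_\psi\d\omega=-\int(G\,\partial_t\zeta+A\nabla\zeta\cdot\nabla G)\d Y$ for $\zeta\in C_0^\infty(B_r(z))$.
\end{enumerate}
\end{lem}

These statements are invariant under normalization. By (ii), $G\lesssim r\,m(z,r)$ on $B_r(z)$. After normalizing at an admissible pair, (i) and (ii) give
\begin{equation}\label{growth}
m(z,r)\lesssim r^{\mu-1}\qquad(z\in\Delta_2,\ r\le1).
\end{equation}

The next lemma handles sums over scales. We write $r\cdot(x,t)=(rx,r^2t)$.

\begin{lem}\label{tail}
Let $K,\vartheta>0$, let $\pi_j$ be probability measures on $\Delta_K$, and let $f$ be bounded. If
\[
g(z,r)\le\sum_{j\ge-K}2^{-j\vartheta}\Big(\int f(z+r\cdot h,2^{-j}r)^2\d\pi_j(h)\Big)^{1/2},
\]
then $\|g\|_{\Delta,\eps}\le C(n,K,\vartheta)\big(\|f\|_{\Delta,\eps}+\|f\|_\infty\big)$.
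\end{lem}

\begin{proof}
Let $\rho$ be the radius of $\Delta$. Translation by $r\cdot h$ changes an average of $f^2$ over $\Delta$ by at most $C\|f\|_\infty^2r/\rho$. Replacing $r$ by $2^{-j}r$ changes the range of integration by a set of $\mathrm dr/r$-measure at most $2|j|$. So the $j$th term has norm at most
\[
2^{-j\vartheta}\big(\|f\|_{\Delta,\eps}^2+C(1+|j|)\|f\|_\infty^2\big)^{1/2}.
\]
Now sum over $j$.
\end{proof}

We turn to the oscillation of $\omega$. Let $\chi_r=|\Delta_r|^{-1}1_{\Delta_r}$ and
\[
\phi_r=\chi_r*\chi_{r/2}*\chi_{r/4}*\cdots.
\]
This is a smooth probability density, even in each coordinate. By symmetry, $\phi_r$ and all the partial products $\chi_r*\dots*\chi_{2^{-j}r}$ lie between $2^{-n-1}\chi_r$ and $2^{n+2}\chi_{2r}$. Put
\[
k_r=\omega*\phi_r,\qquad \alpha(z,r)^2=\fint_{\Delta_r(z)}\Big|\frac{k_{r/2}(z')}{k_r(z)}-1\Big|^2\d z'.
\]
Then $k_r=\chi_r*k_{r/2}$. By doubling, $k_{r/2}(z')\sim k_r(z)\sim m(z,r)$ for $z'\in\Delta_r(z)$, so $\alpha$ is bounded. The following is a version of the criterion in \cite{FKP}.

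\begin{lem}\label{fkp}
If $\Delta\subset\Delta_0$, then
\[
\|\alpha\|_\Delta^2\lesssim1+\fint_{4\Delta}\log_+\frac{m_{4\Delta}}k,\qquad \fint_\Delta\log_+\frac{m_\Delta}k\lesssim1+\|\alpha\|_{4\Delta}^2.
\]
\end{lem}

\begin{proof}
The quotient in the definition of $\alpha$ is comparable to $1$ and has mean $1$. Since $u-1-\log u\sim(u-1)^2$ for $u\sim1$,
\[
D_r:=\log k_r-\chi_r*\log k_{r/2}\sim\alpha(\cdot,r)^2.
\]
Let $\Delta=\Delta_\rho(z)$, $R\in[\rho,2\rho]$ and $r_j=2^{-j}R$. Put $\pi_j=\chi_{r_0}*\dots*\chi_{r_{j-1}}$, with $\pi_0$ the Dirac mass. Telescoping gives
\begin{equation}\label{tele}
\sum_{j<J}\pi_j*D_{r_j}(z)=\int\pi_J(z-z')\log\frac{k_R(z)}{k_{r_J}(z')}\d z'.
\end{equation}
We have $\pi_J*\phi_{r_J}=\phi_R$. So by Jensen's inequality the right-hand side is at most $\int\phi_R(z-\cdot)\log_+(k_R(z)/k)$. The left-hand side dominates $\sum_{1\le j<J}\fint_\Delta\alpha(\cdot,r_j)^2$. Letting $J\to\infty$ and integrating in $R$ proves the first estimate.

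For the second, use Fubini's theorem to choose $R$ such that the left-hand side of \eqref{tele} is at most $C(1+\|\alpha\|_{4\Delta}^2)$ for all $J$. The negative part of the logarithm contributes at most $1$, because $\pi_J*k_{r_J}=k_R$. Hence
\[
\fint_\Delta\log_+\frac{k_R(z)}{k_{r_J}}\lesssim1+\|\alpha\|_{4\Delta}^2.
\]
Since $k_{r_J}\to k$ almost everywhere, Fatou's lemma finishes the proof.
\end{proof}

\begin{lem}\label{weak}
There is a bounded function $a$ that satisfies \eqref{a}, and $\|a\|_\Delta\lesssim1+\|\alpha\|_\Delta$ for $\Delta\subset4\Delta_0$.
\end{lem}

\begin{proof}
Normalize, let $\|\xi\|_s\le1$, and put $\bar k=k_1(0)$. Then $|\int\xi(k_{1/2}-\bar k)|\lesssim\alpha(0,1)$. For $r\le1/2$,
\[
\int\xi(k_{r/2}-k_r)=\frac12\iint\chi_r(z-z')\big(\xi(z)-\xi(z')\big)\big(k_{r/2}(z)-k_{r/2}(z')\big)\d z\d z'.
\]
Use $\chi_r(z-z')\lesssim\int\chi_r(z-z'')\chi_r(z'-z'')\d z''$, and compare both values of $k_{r/2}$ with $k_r(z'')$. This bounds the integral by $Cr^s\int_{\Delta_2}k_r\,\alpha(\cdot,r)$. Summing over $r=2^{-j}$ and using \eqref{growth}, we get
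\[
\Big|\int\xi\,(\mathrm d\omega-\bar k\d z)\Big|\lesssim\alpha(0,1)+\sum_{j\ge1}2^{-j\mu/2}\|\alpha(\cdot,2^{-j})\|_{L^2(\Delta_2)}.
\]
This argument and Lemma \ref{fkp} use only doubling and \eqref{growth}. They therefore apply, on every cube, to the measures $(2L+1+\partial_{x_i}\psi)\d z$. These have densities comparable to $1$, so their functions $\alpha$ are Carleson by Lemma \ref{fkp}. Let $a$ be a large multiple of the sum of the $n+1$ resulting right-hand sides, and apply Lemma \ref{tail}.
\end{proof}

\section{Coarse-graining and Carleson estimates for the coefficients}\label{sec3}

\subsection{A div-curl estimate}
For a cube $V\subset\R^{n+2}$ let
\[
\cC(V)=\{(\nabla w,g)\in L^2(V;\R^{n+1}\times\R^{n+1}):\ w\in L^2(V),\ \partial_tw=\div g\}.
\]
If $V$ has radius $r$ and $F=(\nabla w,g)\in\cC(V)$, the parabolic Poincar\'e inequality reads
\begin{equation}\label{poinc}
\|w-\la w\ra_V\|_{L^2(V)}\lesssim r\|F\|_{L^2(V)}.
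\end{equation}
It follows from the spatial Poincar\'e inequality, since $g$ controls the time derivative of a smooth spatial average of $w$. In particular $\cC(V)$ is closed. It contains the constants.

Let $\cC_0(V)$ be the closure of the set of pairs in $\cC(V)$ with $w,g\in C_0^\infty(V)$. Its elements have mean zero, because $\int g=-\int X\div g=-\int X\partial_tw=0$ for such pairs. Put $\bR(p,q)=(q,p)$.

\begin{lem}\label{perp}
If $F\in L^2(V)$ is orthogonal to $\cC_0(V)$, then $\bR F\in\cC(V)$.
\end{lem}

\begin{proof}
Let $F=(h,\xi)$. Testing against $(0,g)$ with $\div g=0$ shows that $\xi$ is curl free in $X$. So $\xi=\nabla w$, where $w\in L^2(V)$ has mean zero on time slices. Testing against $(\nabla\div\Phi,\partial_t\Phi)$ with $\Phi\in C_0^\infty(V)$ gives $\nabla(\div h-\partial_tw)=0$. Thus the distribution $\div h-\partial_tw$ depends only on $t$. Pairing it with a bump function in $X$ shows that it is the derivative of an $L^2$ function of $t$. After adding this function to $w$ we have $\partial_tw=\div h$.
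\end{proof}

Each cube splits into $2^{n+3}$ children of half the radius. Let $\EE_j$ be the conditional expectation onto the $j$th generation of descendants of $V$. With $\|\cdot\|_2$ the norm of $L^2(V,\mathrm dY/|V|)$, put
\[
[F]=\sum_{j\ge0}2^{-j/2}\|\EE_jF\|_2.
\]
Fix $0\le\varrho\in C_0^\infty(V_{1/2})$ with integral $1$. For a kernel $\Phi$, let $\Phi_j$ be its $L^1$-normalized parabolic dilate to scale $2^{-j}$.

\begin{lem}\label{divcurl}
If $V=V_1$, $\varphi\in C_0^\infty(V_{1/2})$ and $F,F'\in\cC(V)$, then
\[
\Big|\int\varphi\,F\cdot\bR F'\Big|\lesssim\|\varphi\|_{C^2}\,[F]\,\|F'\|_2.
\]
\end{lem}

\begin{proof}
Let $\|\varphi\|_{C^2}\le1$. Write $F=(\nabla w,g)$ and $F'=(\nabla w',g')$, with $\la w\ra_{V_{1/2}}=\la w'\ra_V=0$. By mollification and integration by parts,
\begin{equation}\label{dc}
\int\varphi\,F\cdot\bR F'=\int w\,(w'\partial_t\varphi-g'\cdot\nabla\varphi)-\int w'\nabla\varphi\cdot g.
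\end{equation}
By \eqref{poinc} on the descendants of $V$, the function $f=w'\nabla\varphi$ satisfies
\[
\|f\|_2+2^j\|f-\EE_jf\|_2\lesssim\|F'\|_2.
\]
Expanding in martingale differences bounds the last integral in \eqref{dc} by $C[F]\|F'\|_2$. It remains to prove that $\|w\|_{L^2(V_{1/2})}\lesssim[F]$.

Fix a kernel $\Phi\in C_0^\infty(V_{1/2})$. Since $(\EE_{i+1}-\EE_i)F$ has mean zero on each cube of generation $i$,
\[
\|F*\Phi_j\|_{L^2(V_{1/2})}\lesssim\|\EE_jF\|_2+\sum_{i\ge j}2^{j-i}\|\EE_{i+1}F\|_2\lesssim2^{j/2}[F].
\]
The function $\varrho_1-\varrho_0$ has mean zero, so it is the space-time divergence of a field in $C_0^\infty(V_{1/2})$. As $\partial_tw=\div g$, it follows that $w*(\varrho_{j+1}-\varrho_j)=2^{-j}F*\Phi_j$ for a fixed vector-valued kernel $\Phi$. Summing in $j$ gives $\|w-w*\varrho\|_{L^2(V_{1/2})}\lesssim[F]$. The first derivatives of $w*\varrho$ in space and time are also of the form $F*\Phi$. The ordinary Poincar\'e inequality for $w*\varrho$ completes the proof.
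\end{proof}

\subsection{Effective matrices}
In this subsection $A$ is any matrix on $\R^{n+2}$ satisfying \eqref{ell}. Let $A_s$ and $A_a$ be its symmetric and skew parts. As in \cite{ABM,AKM}, define a symmetric, bounded, uniformly positive matrix $\bA$ by
\[
\bA(p,q)\cdot(p,q)=A_sp\cdot p+A_s^{-1}(q-A_ap)\cdot(q-A_ap).
\]
With $\xi=A_s^{-1}(q-A_ap)$ one has $\bA(p,q)=(A_sp+A_a\xi,\xi)$. Hence
\begin{equation}\label{alg}
(\bR\bA+I)(p,q)=\big(\xi+p,A(\xi+p)\big),\qquad(\bR\bA-I)(p,q)=\big(\xi-p,-A^*(\xi-p)\big).
\end{equation}

For $P\in\R^{2n+2}$ let $Z_V^P$ minimize $\la\bA Z\cdot Z\ra_V$ over $Z\in P+\cC_0(V)$. It is linear in $P$, has mean $P$, and satisfies $\bA Z_V^P\perp\cC_0(V)$. Define
\[
\bA_VP=\la\bA Z_V^P\ra_V.
\]
Then $\bA_VP\cdot P'=\la\bA Z_V^P\cdot Z_V^{P'}\ra_V$. So $\bA_V$ is symmetric, and $\bA_VP\cdot P\sim|P|^2$ by Jensen's inequality and minimality.

Let $Z_j$ be the field that equals $Z_{V'}^P$ on each descendant $V'$ of generation $j$. Then $Z_j\in P+\cC_0(V)$. Put $\mathbf D=\avg_{V'}\bA_{V'}-\bA_V$, where the average is over the children of $V$. By orthogonality,
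\[
\mathbf DP\cdot P=\la\bA(Z_1-Z_0)\cdot(Z_1-Z_0)\ra_V,
\]
so $\mathbf D\ge0$. With $|\cdot|$ the Hilbert--Schmidt norm, define
\begin{equation}\label{defect}
\epsilon(V)^2:=\avg_{V'}|\bA_{V'}|^2-|\bA_V|^2=\avg_{V'}|\bA_{V'}-\bA_V|^2+2\tr(\bA_V\mathbf D).
\end{equation}
Since $\tr(\bA_V\mathbf D)\gtrsim\tr\mathbf D$, this is non-negative, and
\begin{equation}\label{step}
\|Z_1-Z_0\|_2\lesssim\epsilon(V)|P|,\qquad\avg_{V'}|\bA_{V'}-\bA_V|^2\le\epsilon(V)^2.
\end{equation}
Let $\epsilon_j^2$ be the average of $\epsilon(V')^2$ over the descendants of generation $j$, and put
\[
\cE(V)=\sum_{j\ge0}2^{-j/2}\epsilon_j\lesssim1.
\]

\begin{prop}\label{eff}
To every cube $V=V_r(Y)$ one can associate a constant matrix $\bar A_V$, determined by $A|_V$, with $\bar A_Vp\cdot p\ge\kappa|p|^2$ and $|\bar A_V|\lesssim1$, such that the following hold.
\begin{enumerate}
\item[(i)] If $\cH^*v=0$ in $V$, $v,\nabla v\in L^2(V)$, and $\Theta\in C_0^\infty(V_{r/2}(Y);\R^{n+1})$, then
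\[
\big|\la(A-\bar A_V)\Theta\cdot\nabla v\ra_V\big|\lesssim\cE(V)\,\|\Theta\|_{C^2}\,\la|\nabla v|^2\ra_V^{1/2}.
\]
Here the $C^2$ norm is computed after rescaling $V$ to radius $1$.
\item[(ii)] If $V'=V_{r/2}(Y')$ and $\|Y'-Y\|\le r/4$, then $|\bar A_V-\bar A_{V'}|\lesssim\cE(V)+\cE(V')$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $V=V_1$, and we write $\cE=\cE(V)$. Let $\bA_j$ be the function that equals $\bA_{V'}$ on each descendant $V'$ of generation $j$. Then $\EE_jZ_j=P$ and $\EE_j(\bA Z_j)=\bA_jP$. For $|P|\le1$, applying \eqref{step} on the descendants gives
\[
\|Z_j-Z_0\|_2+\|\bA_j-\bA_V\|_2\lesssim\sum_{i<j}\epsilon_i.
\]
The same bound therefore holds for $\|\EE_j(Z_0-P)\|_2$ and $\|\EE_j(\bA Z_0-\bA_VP)\|_2$. Summing in $j$,
\begin{equation}\label{small}
[Z_V^P-P]+[\bA Z_V^P-\bA_VP]\lesssim\cE|P|.
\end{equation}

The lower right block of $\bA_V$ is uniformly positive. So for $p\in\R^{n+1}$ there is a unique $P=(0,q)$ such that the second component of $\bA_VP$ is $p$, and $|P|\lesssim|p|$. Put $U^\pm=(\bR\bA\pm I)Z_V^P$. By Lemma \ref{perp} these fields belong to $\cC(V)$. By \eqref{alg},
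\[
U^+=(\nabla u^+,A\nabla u^+),\qquad U^-=(\nabla u^-,-A^*\nabla u^-).
\]
Thus $\cH u^+=0$, $\cH^*u^-=0$ and $\la\nabla u^\pm\ra_V=p$. Define a bounded matrix $\hat A$ by $\la U^+\ra_V=(p,\hat Ap)$.

Let $|p|=1$. By \eqref{small}, the fields $F^\pm=U^\pm-\la U^\pm\ra_V$ satisfy $[F^\pm]\lesssim\cE$. We use Lemma \ref{divcurl} with three choices of $F'$. First, constant $F'$ gives
\begin{equation}\label{mean}
\Big|\int\varphi F^\pm\Big|\lesssim\cE\|\varphi\|_{C^2}.
\end{equation}
Second, let $F'=(\nabla v,-A^*\nabla v)$. Then $U^+\cdot\bR F'=0$ pointwise, so $F^+\cdot\bR F'=(A-\hat A)p\cdot\nabla v$. Taking for $p$ the basis vectors and for $\varphi$ the components of $\Theta$, we get (i) with $\hat A$ in place of $\bar A_V$.

Third, let $F'=U^+$ and $\varphi=\varrho$. Together with \eqref{mean} and Jensen's inequality, this gives
\[
\hat Ap\cdot p\ge\int\varrho\,A\nabla u^+\cdot\nabla u^+-C\cE\ge\kappa\Big|\int\varrho\nabla u^+\Big|^2-C\cE\ge\kappa-C'\cE.
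\]
So $\bar A_V=\hat A+C'\cE I$ is elliptic and satisfies (i).

For (ii), let $\varphi=\varrho_1(\cdot-Y')$. Apply (i) on both $V$ and $V'$, with $v=u^-$ and $\Theta=\varphi p'$, where $|p'|=1$. Subtracting,
\[
\Big|(\bar A_V-\bar A_{V'})p'\cdot\int\varphi\nabla u^-\Big|\lesssim\cE(V)+\cE(V').
\]
By \eqref{mean}, $\int\varphi\nabla u^-=p+O(\cE)$. Since $p$ and $p'$ are arbitrary unit vectors, (ii) follows.
\end{proof}

If $A$ is independent of $\lambda$, the objects attached to $V_r(\lambda,z)$ depend only on $(z,r)$. We then write $\bA_{z,r}$, $\bar A_{z,r}$, $\epsilon(z,r)$ and $\cE(z,r)$.

\begin{lem}\label{carl}
If $A$ is independent of $\lambda$, then $\cE$ is a Carleson function.
\end{lem}

\begin{proof}
Let $\Delta$ have radius $\rho$, and put $f(r)=\fint_\Delta|\bA_{z,r}|^2\d z\lesssim1$. The centres of the children of a cube of radius $r$ are obtained from its centre by fixed translations of size less than $r$. So \eqref{defect} gives
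\[
\fint_\Delta\epsilon(z,r)^2\d z\le f(r/2)-f(r)+Cr/\rho.
\]
The integral against $\mathrm dr/r$ telescopes, and $\|\epsilon\|_\Delta\lesssim1$. Now apply Lemma \ref{tail}, with $\pi_j$ equidistributed on the centres of the descendants of generation $j$.
\end{proof}

\subsection{An approximate equation for the Green function}

\begin{prop}\label{approx}
Under the hypotheses of either theorem there is a Carleson function $e$ for which \eqref{e} holds.
\end{prop}

\begin{proof}
Normalize, and put $r_j=2^{-j}$. By Lemma \ref{green}(iv), the left-hand side of \eqref{e} equals $|I|$, where
\[
I=\int_\Omega(A-\bar A)\Theta\cdot\nabla G,\qquad\Theta=\nabla\zeta.
\]
We may assume $\|\Theta\|_s\le1$.

\emph{Coefficients independent of $\lambda$.} Take $\bar A=\bar A_{0,8}$. For $z\in\Delta_2$ and $j\ge0$, Proposition \ref{eff}(ii) gives
\[
f_j(z):=\cE(z,r_j)+|\bar A_{z,r_j}-\bar A|\lesssim\cE(0,8)+\sum_{i=-2}^j\cE(z,r_i).
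\]
With $L'=1+L$ and $j\ge0$, put
\[
\Theta^j=\big(\varrho_j*1_{\{\delta>4L'r_j\}}\big)\,(\varrho_j*\Theta),\qquad\Xi^j=\Theta^j-\Theta^{j-1},\qquad\Theta^{-1}=0.
\]
Then $\Theta^j\to\Theta$ boundedly in $\Omega$. Therefore
\[
I=\sum_{j\ge0}\int I_j(Y)\d Y,\qquad I_j(Y)=\int\varrho_j(\cdot-Y)\,(A-\bar A)\Xi^j\cdot\nabla G.
\]
If $I_j(Y)\ne0$, then $Y\in B_2$ and $V_{2r_j}(Y)\subset\Omega\cap B_4$. For such $Y=(\lambda,z)$ let $g_j(Y)^2$ be the average of $|\nabla G|^2$ over $V_{r_j}(Y)$. The rescaled $C^2$ norm of $\Xi^j$ on $V_{r_j/2}(Y)$ is always $O(1)$, and it is $O(r_j^s)$ if $\delta(Y)>11L'r_j$. Hence Proposition \ref{eff}(i) gives
\[
|I_j(Y)|\lesssim f_j(z)\,g_j(Y)\big(r_j^s+1_{\{0<\delta\le11L'r_j\}}(Y)\big).
\]
By Lemma \ref{green}(iii), $\int g_j^2\lesssim1$. In the strip $\{0<\delta\le11L'r_j\}$, Caccioppoli's inequality and Lemma \ref{green}(ii) give $g_j\lesssim r_j^{\mu-1}$. As $s\ge\mu$, we find $\int|I_j|\lesssim r_j^\mu\|f_j\|_{L^2(\Delta_2)}$. Thus
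\[
|I|\lesssim\cE(0,8)+\sum_{i\ge-2}2^{-i\mu}\|\cE(\cdot,r_i)\|_{L^2(\Delta_2)}.
\]
Let $e$ be a large multiple of the right-hand side. It is Carleson by Lemmas \ref{carl} and \ref{tail}.

\emph{Weak DKP coefficients.} Take $\bar A=\la A\ra_{\cW(0,4H)}$. By Lemma \ref{green}(iii), $|I|\lesssim\|A-\bar A\|_{L^2(B_1\cap\Omega)}$. For $r_j\le2H$, Fubini's theorem gives
\[
\int_{B_1\cap\{r_j/2\le\delta<r_j\}}|A-\bar A|^2\lesssim r_j\int_{\Delta_1}\fint_{\cW(z,r_j)}|A-\bar A|^2\d Y\d z.
\]
If $\|z-z'\|\le r/2$, the regions $\cW(z,r)$ and $\cW(z',r/2)$ overlap in a fixed proportion of their measure. So the averages of $A$ over them differ by at most $C(\osc(z,r)+\osc(z',r/2))$. Chaining these estimates and summing over the layers,
\[
|I|\lesssim\osc(0,4H)+\sum_{r_j\le2H}r_j^{1/2}\|\osc(\cdot,r_j)\|_{L^2(\Delta_1)}.
\]
Lemma \ref{tail} applies again.
\end{proof}

\section{Comparison of the measures of flatness}\label{sec4}

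In normalized coordinates put $\nu=\nabla y=(1,-\nabla_x\ell)$ and $Q=\bar A\nu\cdot\nu\sim1$. Integration by parts gives $\int y_+\bH\zeta=-Q\int\zeta_\ell\d z$. So \eqref{e} yields, for every $c\in\R$ and $\zeta\in C_0^\infty(B_1)$,
\begin{equation}\label{lin}
\Big|\int(G-cy_+)\bH\zeta+\int\zeta_\psi\d\omega-cQ\int\zeta_\ell\d z\Big|\le e\|\zeta\|_{1+s}.
\end{equation}
When their arguments are omitted, $a$, $b$, $e$, $E$ and $\Lambda$ are evaluated at the pair at which we have normalized.

\begin{lem}\label{compare}
The estimates \eqref{out} and the first estimate in \eqref{in} hold.
\end{lem}

\begin{proof}
Normalize at an admissible pair. By Lemma \ref{tail} and Proposition \ref{approx}, it is enough to prove
\begin{gather}
b\lesssim\beta(0,2)+\sum_{j\ge1}2^{-j\mu}\|\beta(\cdot,2^{2-j})\|_{L^2(\Delta_2)},\label{c1}\\
\beta(0,2)+\min_c\int_{B_1}|G-cy_+|\lesssim\gamma^*:=\gamma(0,4)+\sum_{j\ge0}2^{-j\mu}\|\gamma(\cdot,2^{-j})\|_{L^2(\Delta_2)},\label{c2}\\
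\alpha(0,1/4)\lesssim\Lambda+e.\label{c3}
\end{gather}

\emph{Proof of \eqref{c1}.} Let $f=\psi-\ell$, and write $f=f*\phi_{1/2}+\sum_rf*(\phi_{r/2}-\phi_r)$, with the sum over $r=2^{-j}$, $j\ge1$. The first term is $O(\beta(0,2))$ on $\Delta_1$. The kernel $\phi_{r/2}-\phi_r$ annihilates affine functions, so
\[
|f*(\phi_{r/2}-\phi_r)(z)|\lesssim r\fint_{\Delta_r(z)}\beta(z',4r)\d z'.
\]
The integral of this over $\Delta_1$ against $\omega$ is at most $C\int_{\Delta_2}r\,m(z',r)\beta(z',4r)\d z'$. Now use \eqref{growth}.

\emph{Proof of \eqref{c2}.} Let $p$ attain $\gamma(0,4)$; its coefficients are bounded. For $z\in\Delta_2$ let $p^j$ attain $\gamma(z,2^{-j})$. The supremum of an affine function on $B_r(z)$ is controlled by its absolute mean on $B_r(z)\cap\Omega$. So by \eqref{growth}, at the point $(\psi(z),z)$ we have
\[
|p-p^0|\lesssim\gamma(0,4)+\gamma(z,1),\qquad|p^j-p^{j+1}|\lesssim2^{-j\mu}\big(\gamma(z,2^{-j})+\gamma(z,2^{-j-1})\big),
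\]
and $|p^j|\lesssim2^{-j\mu}\to0$. Summing gives $\|p_\psi\|_{L^2(\Delta_2)}\lesssim\gamma^*$.

The left-hand side of \eqref{c2} is bounded, so we may assume that $\gamma^*$ is small. With $c=\partial_\lambda p$ we have $p=p_\psi+c\delta$. Average this over $\{z\in\Delta_1,\ 1/2<\delta<1\}$, where $G\sim1$. It follows that $c\sim1$. Hence $p=c(\lambda-\ell'(x))$ with $\|\psi-\ell'\|_{L^2(\Delta_2)}\lesssim\gamma^*$. This gives $\beta(0,2)+\sup_{\Delta_2}|\ell-\ell'|\lesssim\gamma^*$, and then
\[
\int_{B_1}|G-cy_+|\lesssim\int_{B_1\cap\Omega}|G-p|+\sup_{\Delta_1}|\ell-\ell'|+\int_{\Delta_1}|\psi-\ell|\d z\lesssim\gamma^*.
\]

\emph{Proof of \eqref{c3}.} Fix $\eta\in C_0^\infty(-H,H)$ with $\eta=1$ on $[-H/2,H/2]$. For $z'\in\Delta_{1/4}$ apply \eqref{lin} to $\zeta=\eta(\lambda)\phi_{1/8}(z'-z)$, with the constant $c$ from the definition of $\Lambda$. This gives $|k_{1/8}(z')-cQ|\lesssim\Lambda+e$. The number $k_{1/4}(0)\sim1$ is the mean of $k_{1/8}$ over $\Delta_{1/4}$, so \eqref{c3} follows.
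\end{proof}

\section{A rigidity argument}\label{sec5}

Let $\bar A_s$ be the symmetric part of $\bar A$, and let $\Gamma(X,t)$ be the fundamental solution of $\bH$. Define the conormal reflection across $\{y=0\}$ by
\[
\sigma(X,t)=\big(X-2Q^{-1}y\,\bar A_s\nu,\ t\big).
\]
It is a measure-preserving involution with $y\circ\sigma=-y$. Composition with $\sigma$ commutes with $\bH$ and $\bH^*$. Indeed, $\sigma$ is an orthogonal reflection in linear coordinates in which $\bar A_s=I$.

\begin{lem}\label{rigid}
Let $E$ be either $e+b$ or $e+a$. For every $\eps>0$ there are $N\ge1$ and $\eps'>0$ such that, if $(z,Nr)$ is admissible and $E(z,Nr)\le\eps'$, then $\Lambda(z,r)\le\eps$.
\end{lem}

\begin{proof}
Normalize at $(z,r)$. By doubling, the estimates that $E(z,Nr)$ provides on $B_N$ and $\Delta_N$ lose only a factor $C_N\ge1$ in these coordinates. Suppose the lemma fails. Then for each integer $N$ there are an operator, a domain and a pair, with the same structural constants, such that $E(0,N)\le1/(NC_N)$ and $\Lambda(0,1)>\eps$.

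By Lemma \ref{green} we can pass to a subsequence along which the functions $\psi$ and $G$ converge locally uniformly, the measures $\omega$ converge weakly, and the matrices $\bar A$ belonging to $(0,N)$ converge. We use the same letters for the limits. Then $G\ge0$ is continuous, vanishes outside $\Omega$, and grows at most polynomially, by doubling. By \eqref{e},
\begin{equation}\label{limit}
\int G\,\bH\zeta=-\int\zeta_\psi\d\omega\qquad(\zeta\in C_0^\infty(\R^{n+2})).
\end{equation}
We shall prove that $\psi$ is affine and that $G=c(\lambda-\psi)_+$. This forces $\Lambda(0,1)\to0$ along the subsequence, a contradiction.

\emph{Step 1: $\psi$ is affine.} If $E=e+b$, this is immediate from the definition of $b$. Let $E=e+a$. By \eqref{a}, $\nabla_x\psi$ is constant and $\omega=\bar k\d z$ for a constant $\bar k\sim1$. It remains to show that $\psi$ is independent of $t$.

Passing to the limit in Lemma \ref{green}(i) gives $G\sim\delta$ in $\Omega$. Put
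\[
U(\lambda,z)=\int_{-\infty}^\lambda G(\lambda',z)\d\lambda',
\]
so that $U\sim\delta_+^2$. Apply \eqref{limit} to $\int_\lambda^\infty\zeta(\lambda',z)\d\lambda'$, cut off far below the graph. The result is the obstacle problem
\[
\bH^*U=-\bar k\,1_{\{U>0\}}\qquad\text{in }\R^{n+2}.
\]
Interior estimates on cubes of radius comparable to $\delta$ give $|\partial_tU|\lesssim1$ in $\Omega$. Since $U$ is continuous and vanishes outside $\Omega$, it is globally Lipschitz in $t$.

Fix $h\in\R$ and let $w(X,t)=U(X,t+h)-U(X,t)$. On the open set $\{w>0\}$ we have $U(X,t+h)>0$, and hence $\bH^*w\le0$. So $w_+$ is a bounded continuous subsolution in the whole space, and
\[
w_+(X,t)\le\int w_+(X',t+T)\,\Gamma(X'-X,T)\d X'\qquad(T>0).
\]
The integrand vanishes on $\{\lambda'<\psi(x',t+T+h)\}$. By the Lip$(1,1/2)$ condition, this set has Gaussian measure at least $c_0>0$ once $T$ is large, with $c_0$ independent of $(X,t)$. Thus $\sup w_+\le(1-c_0)\sup w_+$, and $w\le0$. As $h$ is arbitrary, $U$ is independent of $t$. The same is then true of $\Omega=\{U>0\}$.

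\emph{Step 2: $G$ is linear in $\Omega$.} Now $\Omega=\{y>0\}$, where $y=\lambda-\psi=\nu\cdot X$. The odd extension $G-G\circ\sigma$ solves $\bH^*v=0$ in the whole space and has polynomial growth. It is therefore a polynomial. Let $P\not\equiv0$ be its leading parabolically homogeneous part. Then $\bH^*P=0$ and $yP\ge0$. Since $\bar A_s\nu\cdot\nabla\Gamma=-y\Gamma/(2t)$, we have for every $t>0$
\[
\bar A_s\nu\cdot\nabla P(0)=\int(\bar A_s\nu\cdot\nabla P)(X,t)\,\Gamma(X,t)\d X=\frac1{2t}\int y\,P(X,t)\,\Gamma(X,t)\d X.
\]
The right-hand side is positive for some $t$. So $\nabla P(0)\ne0$, and $P$ has degree one. Hence $G=cy_+$.
\end{proof}

\section{Proof of the Key Lemma}\label{sec6}

We claim that for every small $\theta$ there is $\eps>0$ such that, for admissible pairs,
\begin{equation}\label{flat}
\Lambda(z,r)\le\eps\quad\Longrightarrow\quad\gamma(z,\theta r)\le C\theta\Lambda(z,r)+C_\theta E(z,r).
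\end{equation}
This implies the Key Lemma. Indeed, take $N$ and $\eps'$ from Lemma \ref{rigid}. If $\Lambda(z,r)>\eps$, then $E(z,Nr)>\eps'$, and the required estimate holds because $\gamma$ is bounded.

To prove \eqref{flat}, normalize at $(z,r)$. Implicit constants below do not depend on $\theta$. Put
\[
\tau=\Lambda+\sup_{\Delta_1}|\psi-\ell|,\qquad D=E+\tau^\mu\Lambda.
\]
The function $\psi-\ell$ is Lip$(1,1/2)$ and has norm $O(\eps)$ in $L^2(\Delta_2)$. Hence $\tau\lesssim\eps^{2/(n+4)}$. In particular there is a structural constant $\rho>0$ such that $B_\rho\cup\sigma(B_\rho)\subset B_1$ for small $\eps$. We assume $\theta<\rho/4$.

Let $c$ attain the minimum in the definition of $\Lambda$. Since $\int_{B_1}G\sim1$, we have $c\sim1$. If $\eps$ is small in terms of $\theta$, then $\fint_{B_\theta}G\ge c\fint_{B_\theta}y_+-C_\theta\eps\gtrsim\theta$. As $G\lesssim\theta\,m(0,\theta)$ on $B_\theta$, this gives
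\begin{equation}\label{lower}
m(0,\theta)\gtrsim1.
\end{equation}

\emph{Step 1: reflection.} We find a constant $c_1$ and a sign such that the functions $g=G-c_1y_+$ and $v=g\pm g\circ\sigma$ satisfy
\begin{equation}\label{almost}
|c_1-c|+\|v\|_{L^1(B_\rho)}\lesssim\Lambda+D,\qquad\Big|\int v\,\bH\zeta\Big|\lesssim D\|\zeta\|_{1+s}\quad(\zeta\in C_0^\infty(B_\rho)).
\end{equation}
Let $\|\zeta\|_{1+s}\le1$ and put $\zeta^\pm=\zeta\pm\zeta\circ\sigma\in C_0^\infty(B_1)$. Then $\int v\,\bH\zeta=\int g\,\bH\zeta^\pm$.

If $E=e+b$, take $c_1=c$ and the minus sign. Then $\zeta^-_\ell=0$ and $|\zeta^-_\psi|\lesssim|\psi-\ell|$. So \eqref{almost} follows from \eqref{lin} and the definition of $b$.

If $E=e+a$, take the plus sign and write $\xi=\zeta^+_\ell$. The derivative of $\zeta^+$ in the direction $\bar A_s\nu$ vanishes on $\{y=0\}$. The vector $(1,0)-Q^{-1}\bar A_s\nu$ is tangent to this plane; let $q\in\R^n$ be its $x$-component. Then $(\partial_\lambda\zeta^+)_\ell=q\cdot\nabla_x\xi$, and Taylor's formula gives
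\[
\zeta^+_\psi=F+O(|\psi-\ell|^{1+s}),\qquad F=\xi+(\psi-\ell)\,q\cdot\nabla_x\xi.
\]
Both $\zeta_\psi^+$ and $F$ are supported in $\Delta_1$, and $\|F\|_s\lesssim1$. The integral of the remainder against $\omega$ is $O(\tau^s\Lambda)$. Use \eqref{a} for $\omega$, integrate by parts in $x$, and use \eqref{a} for $\nabla_x\psi$:
\begin{align*}
\int\zeta^+_\psi\d\omega&=\bar k\int F\d z+O(D)=\bar k\int\xi\,\big(1-q\cdot(\nabla_x\psi-\nabla_x\ell)\big)\d z+O(D)\\
&=c_1Q\int\xi\d z+O(D).
\end{align*}
Here $c_1=Q^{-1}\bar k\,(1-q\cdot(\bar p-\nabla_x\ell))$ does not depend on $\zeta$. Now \eqref{lin}, with $c_1$ in place of $c$, gives the second estimate in \eqref{almost}. Apply that estimate to a fixed $\zeta\ge0$ that equals $1$ on $B_{\rho/2}$. For this $\zeta$ we have $|\int y_+\bH\zeta^+|\sim1$ and $|\int(G-cy_+)\bH\zeta^+|\lesssim\Lambda$. Hence $|c_1-c|\lesssim\Lambda+D$, and the bound on $\|v\|_{L^1(B_\rho)}$ follows.

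\emph{Step 2: interior approximation.} Fix $\eta\in C_0^\infty(B_\rho)$ with $\eta=1$ on $B_{\rho/2}$. Let $f\in C_0^\infty(B_{\rho/4})$ with $|f|\le1$. Since $s<1$, the bounds for the heat kernel give $\|\eta\,(\Gamma*f)\|_{1+s}\lesssim1$. Moreover,
\[
\int vf=\int v\,\bH\big(\eta\,(\Gamma*f)\big)+\int hf,\qquad h(Y)=-\int v\,[\bH,\eta]\,\Gamma(\cdot-Y).
\]
The coefficients of the commutator vanish on $B_{\rho/2}$, so $\|h\|_{C^2(B_{\rho/4})}\lesssim\Lambda+D$. By \eqref{almost} and duality, $\|v-h\|_{L^1(B_{\rho/4})}\lesssim D$. Put $p(X)=h(0)+\nabla h(0)\cdot X$. Its coefficients are $O(\Lambda+D)$, and
\begin{equation}\label{vp}
\fint_{B_\theta}|v-p|\le C\theta^2(\Lambda+D)+C_\theta D.
\end{equation}

\emph{Step 3: return to $G$.} The set $S=B_1\cap\Omega\cap\{y<0\}$ has measure $O(\Lambda)$. On $S$ we have $\delta\le\tau$ and $|y|\le\tau$, so $G\lesssim\tau^\mu$ by Lemma \ref{green}(ii). Since $|c_1|\lesssim1$ and $\Lambda\le\tau$,
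\[
\int_S\big(G+|c_1y|+|p|\big)\lesssim\Lambda(\tau^\mu+\Lambda+D)\lesssim D.
\]
On $B_\theta\cap\{y>0\}$ we have $G-c_1y-p=v-p\mp G\circ\sigma$. The integral of $G\circ\sigma$ over this set is at most $\int_SG$. Together with \eqref{vp}, these estimates give
\[
\fint_{B_\theta\cap\Omega}|G-(c_1y+p)|\le C\theta^2\Lambda+C_\theta D.
\]
The function $c_1y+p$ is affine. Dividing by $\theta\,m(0,\theta)$ and using \eqref{lower},
\[
\gamma(0,\theta)\le(C\theta+C_\theta\tau^\mu)\Lambda+C_\theta E.
\]
Choose $\eps$ so small that $C_\theta\tau^\mu\le\theta$. This proves \eqref{flat} and the Key Lemma. \qed

\end{document}
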